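\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Per}{\mathcal P}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathbb X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Groups quasi-isometric to limit groups are virtually limit groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Messerla showed that a group quasi-isometric to a limit group belongs to a class $\mathcal{ATEH}$ of relatively hyperbolic groups with an elementary hierarchy. We prove that such a group has a finite index subgroup which is itself a limit group. The proof combines a pattern rigidity theorem, a version of Leighton's covering theorem for limit groups, and a combination theorem for attaching surfaces. We also give a hyperbolic group in $\mathcal{ATEH}$ which is not quasi-isometric to any limit group.
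\end{abstract}

\section{Introduction}

Quasi-isometric rigidity asks which algebraic properties of a finitely generated group can be recovered, up to finite index, from its large scale geometry. Splittings are a basic tool here. Papasoglu and Whyte showed that quasi-isometries preserve the $1$--ended factors of an accessible group \cite{PW}. Haulmark and Hruska showed that they preserve the canonical JSJ tree of a relatively hyperbolic group \cite{HH}.

The limit groups of Sela \cite{Sela} are the finitely generated fully residually free groups. They are hyperbolic relative to abelian subgroups \cite{Dahmani,Alibegovic} and have finite cyclic hierarchies. Messerla \cite{Messerla} introduced the class $\mathcal{ATEH}$ of groups which are hyperbolic relative to virtually abelian subgroups and have a finite relative elementary hierarchy ending in virtually free, abelian or Fuchsian groups. He proved that this class is closed under quasi-isometry. He deduced that a group quasi-isometric to a limit group is LERF and virtually toral relatively hyperbolic. This leaves open whether residual freeness can itself be recovered from the geometry. Our main result is that it can.

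\begin{theorem}\label{Main}
Every finitely generated group quasi-isometric to a limit group has a finite index subgroup which is a limit group.
\end{theorem}

Finite index is necessary even for torsion-free groups, as the closed surface of Euler characteristic $-1$ shows. Beyond the classical cases of free, abelian and surface groups, the closest earlier results concern $1$--ended groups with no quadratically hanging JSJ vertices. For these, Shepherd and Woodhouse proved that quasi-isometry implies commensurability when the group is hyperbolic relative to virtually abelian subgroups and the vertex groups are virtually free \cite{SW}. Taam and Touikan proved the same for hyperbolic groups whose rigid vertex groups are closed surface groups \cite{TT}. Theorem \ref{Main} has no restriction on the vertex groups or on the length of the hierarchy. Its conclusion is strictly stronger than membership in $\mathcal{ATEH}$:

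\begin{theorem}\label{Example}
There is a torsion-free hyperbolic group in $\mathcal{ATEH}$ which is not quasi-isometric to any limit group.
\end{theorem}

The proof of Theorem \ref{Main} uses the results of \cite{Messerla} and three new ones. The first concerns the rigid pairs which occur in JSJ decompositions (Definition \ref{RigidDef}).

\begin{theorem}\label{Pattern}
Let $(\Gamma,\Per)$ be a rigid pair, where $\Gamma$ is a limit group. The group of quasi-isometries of $\Gamma$ preserving $\Per$ acts on a connected locally finite graph, on which $\Gamma$ acts freely and cocompactly.
\end{theorem}

Cashen and Macura proved this for free groups \cite{CashenMacura}, and rigidity for filling patterns in surface groups goes back to Kapovich and Kleiner \cite{KK}. Cashen and Martin ask whether rigid vertex groups of hyperbolic groups are always quasi-isometrically rigid relative to their edge groups \cite{CashenMartin}.

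\begin{theorem}\label{Leighton}
Suppose $\Gamma$ and $\Gamma'$ act freely and cocompactly on a connected locally finite graph $X$, and that $\Gamma$ is a limit group. Then some conjugate of $\Gamma'$ in $\mathrm{Aut}(X)$ is commensurable with $\Gamma$.
\end{theorem}

When $X$ is a tree this is Leighton's theorem \cite{Leighton,BK}. Our proof builds on the use of Haar measure to solve gluing equations in \cite{Woodhouse,SW}. The last ingredient deals with quadratically hanging vertices, where commensurability can fail.

\begin{theorem}\label{Surfaces}
Let $G$ split as a finite bipartite graph of groups. Suppose that the vertex groups of one kind are limit groups. Suppose that those of the other kind are fundamental groups of compact orientable surfaces of positive genus, whose boundary components are the incident edges. Then $G$ is virtually a limit group.
\end{theorem}

Wise showed that certain graphs of free groups with cyclic edge groups are virtually limit groups \cite{WiseVirtual}.

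Sections \ref{SecPrelim} and \ref{SecSplit} collect background on limit groups and their splittings. Theorems \ref{Pattern}, \ref{Leighton} and \ref{Surfaces} are proved in Sections \ref{SecQI}, \ref{SecCovers} and \ref{SecTowers}, which are independent of one another. They are combined in Section \ref{SecMain} to prove Theorem \ref{Main}. Section \ref{SecExample} contains the proof of Theorem \ref{Example}.

\section{Preliminaries}\label{SecPrelim}

We refer to \cite{Sela,BFNotes} for the basic theory. Limit groups are finitely presented and torsion-free, and their maximal abelian subgroups are malnormal. The class is closed under finitely generated subgroups, free products, and extensions of centralizers $L*_A(A\times\Z^r)$, where $A$ is maximal abelian in $L$.

\begin{definition}[Tower]
A group $M$ is a \emph{tower of length $n$} over $B$ if there are groups $B=M_0<\dots<M_n=M$ with $M_j=M_{j-1}*_{\langle c_j\rangle}(\langle c_j\rangle\times\Z^{r_j})$, where $\langle c_j\rangle$ is maximal abelian in $M_{j-1}$.
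\end{definition}

Every limit group embeds in a tower over a free group \cite{KM}. Here repeated extensions of one centralizer have been merged into a single step.

A group $\Gamma$ is \emph{toral relatively hyperbolic} if it is torsion-free and hyperbolic relative to finitely generated abelian subgroups. By a \emph{peripheral structure} on $\Gamma$ we mean a finite union of conjugacy classes of maximal abelian subgroups which includes all the non-cyclic ones. The group is hyperbolic relative to any such structure \cite{OsinElem}. Limit groups are toral relatively hyperbolic, and their finitely generated subgroups are relatively quasi-convex and undistorted \cite{Dahmani,Hruska}.

Choose a representative $A_0$ of each conjugacy class of maximal abelian subgroups. The \emph{flat} of $A=\gamma A_0\gamma^{-1}$ is the coset $|A|=\gamma A_0$. The flats of a fixed peripheral structure have the following properties \cite{DS,Sisto}. Projection always means nearest point projection.
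\begin{enumerate}[label=(F\arabic*)]
\item The $r$--neighborhoods of distinct flats have uniformly bounded intersection. The projection of one flat to another is uniformly bounded.
\item A quasi-geodesic whose endpoints have distant projections to a flat passes near both projections.
\item If a quasi-isometric embedding takes a flat into some neighborhood of a flat, then the size of the neighborhood is bounded in terms of its constants.
\end{enumerate}

\begin{theorem}[{\cite[Theorems 1.1--1.3]{Messerla}}]\label{Mes}
A finitely generated group quasi-isometric to a limit group is LERF and virtually toral relatively hyperbolic.
\end{theorem}

Limit groups are virtually compact special \cite{WiseQCH}. Their sufficiently deep peripherally finite Dehn fillings are therefore virtually special \cite[Theorem 2]{Einstein}, and so residually finite. The finite peripheral quotients embed in these fillings \cite{OsinFill}. This gives the following form of omnipotence.

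\begin{theorem}\label{Omni}
Let $\Gamma$ be toral relatively hyperbolic and virtually a limit group, and let $A_1,\dots,A_k$ represent a peripheral structure. There are finite index subgroups $\dot A_i\le A_i$ such that, for all finite index $B_i\le\dot A_i$, some finite index normal subgroup $\Delta$ of $\Gamma$ has $\Delta\cap A_i=B_i$ for every $i$.
\end{theorem}

\section{Splittings}\label{SecSplit}

An \emph{abelian splitting} is an action on a tree with no inversions, no global fixed point, and abelian (possibly trivial) edge stabilizers. It is \emph{relative} to a family of subgroups if each member is elliptic.

\begin{definition}[Surface and Rigid Pairs]\label{RigidDef}
Let $\Per$ be a peripheral structure on a non-abelian group $\Gamma$. We call $(\Gamma,\Per)$ a \emph{surface pair} if $\Gamma$ is the fundamental group of a compact surface, possibly closed, and $\Per$ is the family of boundary subgroups. We call it \emph{rigid} if it is not a surface pair and $\Gamma$ has no abelian splitting relative to $\Per$.
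\end{definition}

By the Convergence Group Theorem, surface pairs are those whose Bowditch boundary is a circle. Quasi-isometries of pairs induce homeomorphisms of Bowditch boundaries \cite{Groff}.

\begin{theorem}[\cite{GL,HH}]\label{JSJ}
A $1$--ended non-abelian toral relatively hyperbolic group $\Gamma$ acts minimally on a bipartite JSJ tree $T$, with \emph{flat} and \emph{non-flat} vertices, as follows.
\begin{enumerate}
\item The stabilizers of flat vertices are distinct maximal abelian subgroups.
\item At a non-flat vertex $v$, the edge groups are distinct maximal abelian subgroups of $\Gamma_v$. Together with the non-cyclic maximal abelian subgroups they form a peripheral structure $\Per_v$.
\item Each $(\Gamma_v,\Per_v)$ is a surface pair or is rigid. In the rigid case $\Gamma_v$ is elliptic in every abelian splitting of $\Gamma$ relative to its non-cyclic abelian subgroups.
\item A quasi-isometry between two such groups induces a type preserving isomorphism of trees, and coarsely preserves the corresponding cosets of vertex and edge groups.
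\end{enumerate}
\end{theorem}

Our inductions use the following \emph{complexity} of a limit group $\Gamma$. It is $0$ if $\Gamma$ is abelian. Otherwise let $n$ be the least length of a tower over a free group containing $\Gamma$. The complexity is $2n+1$ if $\Gamma$ is $1$--ended, and $2n+2$ if not. The $1$--ended Grushko factors of a group with infinitely many ends have smaller complexity. If $\Gamma$ is $1$--ended and non-abelian, the last step of the tower gives an abelian splitting relative to the non-cyclic abelian subgroups. Rigid vertex groups therefore lie in a shorter tower. Thus, unless $\Gamma$ is a closed surface group, all non-flat vertex groups of $T$ have smaller complexity.

\begin{lemma}\label{Boundary}
If $(\Gamma,\Per)$ is rigid, then $\M=\partial(\Gamma,\Per)$ is a Peano continuum without cut points. The space $\M\setminus\{a\}$ has two ends if $a$ is fixed by a cyclic member of $\Per$, and one end otherwise.
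\end{lemma}
\begin{proof}
The first statement is due to Bowditch \cite{BowRH,BowPer}. A non-parabolic local cut point would lie in an exact cut pair \cite{Haulmark}. Since $\M$ is not a circle, the JSJ tree relative to $\Per$ would then be non-trivial \cite{HH}. If $a$ is parabolic, then $\M\setminus\{a\}$ has as many ends as the stabilizer of $a$ \cite[Theorem 1.3]{Haulmark}.
\end{proof}

We will recognize limit groups using a special case of Sela's theorem that constructible limit groups are limit groups.

\begin{theorem}[\cite{Sela,BFNotes}]\label{Strict}
Let $G$ split as in Theorem \ref{Surfaces}. Suppose that some homomorphism from $G$ to a limit group is injective on each vertex group of the first kind, and has non-abelian image on each surface group. Then $G$ is a limit group.
\end{theorem}

\section{Quasi-Isometries of Rigid Pairs}\label{SecQI}

In this section $(\Gamma,\Per)$ is a rigid pair and $\Gamma$ is a limit group. Let $\G\ge\Gamma$ be the group of quasi-isometries, modulo finite distance, which permute $\Per$ up to finite Hausdorff distance. A $\Gamma$--set is \emph{cofinite} if it has finitely many orbits. The word \emph{bounded} means bounded independently of $g\in\G$. Our goal is the following.

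\begin{theorem}\label{Cofinite}
For each $n$, every $\G$--orbit in $\Per^n$ is cofinite.
\end{theorem}

This implies Theorem \ref{Pattern}. Take as vertex set an orbit of ordered pairs of distinct members of $\Per$, and add finitely many $\G$--orbits of edges to make it connected. We prove Theorem \ref{Cofinite} by induction on complexity.

\begin{definition}[Classes]
A maximal abelian subgroup $A$ is \emph{visible} if each $g\in\G$ takes it to within finite Hausdorff distance of a maximal abelian subgroup $gA$, and $\G A$ is cofinite. A finite set of visible subgroups is \emph{tame} if its $\G$--orbit is cofinite. A \emph{class} is a maximal set of at least two visible subgroups all of whose finite subsets are tame.
\end{definition}

Members of $\Per$ are visible. Since $\G$ permutes the $1$--ended Grushko factors and their JSJ trees, the flat vertex groups of these trees are also visible. We identify a flat vertex with its stabilizer.

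A set $\{A_i\}$ is tame exactly when the flats $|gA_i|$ pass within bounded distance of a common point. By (F1), two tame sets with two common elements have tame union. Hence each tame pair lies in exactly one class. For a class $z$, fix a pair $x=(A,B)$ in $z$, and let $o_z(g)\in\Gamma$ be at bounded distance from $|gA|$ and $|gB|$. A visible subgroup $C$ lies in $z$ if and only if $d(o_z(g),|gC|)$ is bounded.

Let $\Gamma_z$ be the stabilizer of $z$. Let $\X$ be the cusped space of $\Gamma$ relative to its non-cyclic maximal abelian subgroups. Let $\Lambda_z\subset\partial\X$ be the set of fixed points of loxodromic elements of $\Gamma_z$.

\begin{lemma}\label{ClassLemma}
Let $z$ be a class.
\begin{enumerate}[label=(\arabic*)]
\item If $\Gamma_z=\Gamma$, then $z$ contains every visible subgroup.
\item For distinct $\xi,\eta\in\Lambda_z$, the geodesic $(g\xi,g\eta)$ is at bounded distance from $o_z(g)$.
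\item Let $\xi_1,\xi_2,\eta_1,\eta_2\in\Lambda_z$ be distinct. If uniformly quasi-convex sets $C_g\subset\X$ are at bounded distance from each geodesic $(g\xi_i,g\eta_j)$, then they are at bounded distance from $o_z(g)$.
\item If $\Gamma_z\cap\Gamma_{z'}$ is non-abelian, then $z=z'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H=\langle s_1,\dots,s_r\rangle\le\Gamma_z$. Form the graph with vertex set $\G x$ and edge set $\bigcup_i\G(x,s_ix)$. Both sets are cofinite, and $\Gamma$ acts freely on the vertices. The components lie in finitely many $\Gamma$--orbits and have finitely generated, hence undistorted, stabilizers. They are therefore uniformly quasi-isometrically embedded in $\Gamma$. The component $Y$ of $x$ contains $Hx$, and $g$ restricts to an isomorphism $Y\to gY$. So the maps $h\mapsto o_z(gh)$ are uniform quasi-isometric embeddings of $H$, each at finite distance from $g|_H$. Taking $H=\Gamma$ and using (F3) gives (1).

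For (2), choose $H$ containing loxodromic elements fixing $\xi$ and $\eta$. Let $\sigma$ be an eventually periodic path in $Y$ from $\xi$ to $\eta$ through $x$. The paths $g\sigma$ are uniform quasi-geodesics in $\Gamma$. It suffices to show that they spend bounded time near each non-cyclic flat, since they are then uniform quasi-geodesics in $\X$.

Suppose $gY$ has a large intersection with a given neighborhood of $|C|$. By relative quasi-convexity, this intersection is at bounded distance from a flat of the stabilizer of $gY$, and only finitely many orbits of such flats occur. By (F3), the isomorphism $g^{-1}$ takes it into a bounded neighborhood of $|g^{-1}C|$. The fixed path $\sigma$ spends bounded time in such a neighborhood. This proves (2).

By (2), the rays from $o_z(g)$ to the $g$--images of finitely many points of $\Lambda_z$ diverge uniformly. In (3), the set $C_g$ comes near two different rays, and hence near $o_z(g)$. In (4), both $o_z(g)$ and $o_{z'}(g)$ are near the center of the same ideal triangle.
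\end{proof}

It now suffices to find a $\Gamma$--invariant class. We begin with the $1$--ended factors.

\begin{lemma}\label{OneEnded}
Let $\Gamma_1$ be a non-abelian $1$--ended Grushko factor of $\Gamma$, possibly $\Gamma$ itself. Let $\mathcal H$ consist of the members of $\Per$ in $\Gamma_1$ and the non-abelian groups of the form $\Gamma_z\cap\Gamma_1$. If $\Gamma_1$ has no abelian splitting relative to $\mathcal H$, then $\Gamma_1\le\Gamma_z$ for some class $z$.
\end{lemma}
\begin{proof}
Let $T$ be the JSJ tree of $\Gamma_1$.

\emph{Step 1. If $H\in\mathcal H$ is not elliptic, the flat vertices of its minimal subtree lie in one class $z_H$.} The tuples formed by a member of $\Per$ and $m$ consecutive flat vertices of its axis make up a cofinite $\G$--invariant set. This deals with $H\in\Per$. Suppose $H=\Gamma_z\cap\Gamma_1$, and let $c$ be a flat vertex on the axis of $h\in H$. Then $c$ separates two points of $\Lambda_z$ near the attracting point of $h$ from two points near the repelling point. The four geodesics between their $g$--images pass near the horoball or axis of $gc$. So $c\in z$ by Lemma \ref{ClassLemma}(3).

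\emph{Step 2. Each non-flat vertex $v$ has a class $z_v$ with $\Gamma_v\le\Gamma_{z_v}$, and $z_H=z_v$ whenever the minimal subtree of $H$ contains $v$.} If $v$ is rigid, apply the inductive hypothesis to $(\Gamma_v,\Per_v)$. As $\G v$ is cofinite, all neighbors of $v$ lie in one class, which has the required properties.

Suppose instead that $\Gamma_v=\pi_1\Sigma$, where $\Sigma$ is hyperbolic with geodesic boundary. Elements of $\G$ respect the circles at infinity of such vertices. They therefore take crossing geodesics to crossing geodesics, and these come within bounded distance in $\X$. Call a member of $\Per$ a \emph{curve} if it is a non-boundary cyclic subgroup of $\Gamma_v$. Let $\mathcal L$ consist of the curves and the neighbors of $v$, and put $H_z=\Gamma_z\cap\Gamma_v$. When $H_z$ is non-abelian, let $C_z\subset\widetilde\Sigma$ be the convex hull of its limit set. We make three observations.

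(a) \emph{If $p,q\in\mathcal L$ are distinct members of $z$, then $H_z$ meets both non-trivially.} Let $1\ne a\in p\cap\Gamma_v$ preserve orientation. Consider the limit points on the circle of all $q'$ with $(p,q')\in\G(p,q)$. They form finitely many $\langle a\rangle$--orbits, so only finitely many lie between a limit point of $q$ and its $a$--translate. This number is preserved by $\G$. Modulo $\Gamma$, each triple $g(p,q,aq)$ has the form $(p_1,q_1,b^mq_2)$. Here $(p_1,q_1,q_2)$ ranges over a finite set, and $b$ generates the intersection of $p_1$ with the relevant surface group. The corresponding number tends to infinity with $|m|$. So $m$ is bounded and $\{p,q,aq\}$ is tame. Hence $az=z$.

(b) \emph{If the axis of a curve $p$ separates the limit set of a non-abelian $H_z$, then it lies in $C_z$.} Lemma \ref{ClassLemma}(3) gives $p\in z$. Now apply (a) to $p$ and an $H_z$--translate of $p$.

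(c) \emph{If the interiors of $C_z$ and $C_{z'}$ meet, then $z=z'$.} There are two geodesics, with four distinct endpoints in $\Lambda_{z'}$, which each separate the limit set of $H_z$. By Lemma \ref{ClassLemma}(3), $o_z(g)$ is near both of their images. By Lemma \ref{ClassLemma}(2) it is then near $o_{z'}(g)$.

Let $\delta$ be a simple closed geodesic in the interior of $\Sigma$. It defines an abelian splitting of $\Gamma_1$, in which some element $h$ of some $H\in\mathcal H$ is hyperbolic. We claim that a lift of $\delta$ crosses the axis of a curve or meets the interior of some $C_z$. After conjugating $H$, there are two cases.
\begin{itemize}
\item The axis of $h$ in $T$ passes through two neighbors of $v$ separated by a lift of $\delta$. Then Step 1 and (a) apply.
\item We have $h\in\Gamma_v$, and its axis crosses a lift of $\delta$. If $H$ is not a curve, then $H=\Gamma_z\cap\Gamma_1$. Either $H\le\Gamma_v$ or $v$ lies in the minimal subtree of $H$. In both cases $H_z$ is non-abelian and contains $h$.
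\end{itemize}
This proves the claim.

Some $H_z$ is non-abelian. If $\Sigma$ has boundary, some member of $\mathcal H$ has minimal subtree containing an edge at $v$, and (a) applies. If $\Sigma$ is closed and two curves cross, they form a tame pair, since crossing pairs are cofinite. Again (a) applies. In the remaining case there is a geodesic $\delta$ crossing no curve, and the claim applies.

For such a $z$, (c) shows that the interior of $C_z$ modulo $H_z$ embeds in $\Sigma$. It has finite area, so $H_z$ is finitely generated and the frontier of $C_z$ covers simple closed geodesics. By (b) and (c), these cross no curve and their lifts meet the interior of no $C_{z'}$. By the claim they lie in $\partial\Sigma$. Thus $C_z=\widetilde\Sigma$, and $H_z=\Gamma_v$ by (c). The assertion about $z_H$ follows from (a) and Lemma \ref{ClassLemma}(4).

\emph{Step 3.} Partition the neighbors $v$ of each flat vertex according to $z_v$. Blow the flat vertex up to a star with one leaf for each part, and collapse all the old edges. The resulting tree has abelian edge stabilizers, and $\mathcal H$ is elliptic by Step 2. If two classes $z_v$ differed, non-abelian groups would fix two different vertices, and there would be no global fixed point. So all $z_v$ agree.
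\end{proof}

Now suppose that $\Gamma$ has infinitely many ends. A \emph{cut} is a continuous function $\partial\X\to\Z/2$, modulo constants. Equivalently, it is such a function on the space of ends of $\Gamma$. A \emph{line} is a cyclic member of $\Per$ lying in no $1$--ended factor. The \emph{support} of a cut is the finite set of lines whose endpoints it separates, and its \emph{weight} is the size of its support. A non-zero cut is \emph{indecomposable} if it is not a sum of cuts of smaller weight. The use of indecomposable cuts follows \cite{CashenMacura}.

The boundary $\M=\partial(\Gamma,\Per)$ is obtained from $\partial\X$ by identifying the two endpoints of each cyclic member of $\Per$ \cite{Yang}. By Lemma \ref{Boundary}, cuts are the same as locally constant functions on complements of finite subsets of $\M$. In particular a cut is determined by its support, and no cut has weight $1$.

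Cuts have the following compactness property. Suppose that their supports have fixed size and converge to a finite set in $\M$. The complement of that set has finitely many components, so a subsequence converges locally uniformly on it to a cut. A line which belongs to all the supports, and is not a limit of other points of the supports, is in the support of the limit.

\begin{lemma}\label{Cuts}
The support of an indecomposable cut is tame. All such supports containing a given line lie in one class.
\end{lemma}
\begin{proof}
First, no cut has support $\{p,q\}$. Otherwise, adding translates would give cuts with support $\{\gamma p,q\}$ for all $\gamma\in\langle p,q\rangle$ with $\gamma p\neq q$. Letting $\gamma p$ tend to a non-parabolic point would give a cut of weight $1$.

Suppose $\chi_n$ are indecomposable cuts of weight $k$ in distinct $\Gamma$--orbits. Work in the cusped space of $(\Gamma,\Per)$, and choose $p_n,q_n$ in the support of $\chi_n$ with horoballs at maximal distance $D_n$. If $D_n$ were bounded, all $k$ horoballs would be near one point of the Cayley graph, which allows only finitely many orbits. So we may assume $D_n\to\infty$. Translate so that the point of the horoball of $q_n$ nearest to that of $p_n$ is the identity, and pass to a subsequence.

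Then $q_n=q$ is constant and $p_n\to a\ne q$. Every other point of the support is either constant or has horoball receding from the identity. In the latter case it also tends to $a$, since otherwise its horoball would be farther than $D_n$ from that of $p_n$. Let $S'$ consist of the constant points other than $a$, and let $S_n''$ be the rest of the support. A limit cut $\chi$ has support containing $S'$ and contained in $S'\cup\{a\}$. The cut $\chi+\chi_n$ is non-zero, with support in $S''_n\cup\{a\}$. Both have weight at least $3$, so $|S'|,|S''_n|\ge2$. Both therefore have weight less than $k$, a contradiction. So the $\G$--invariant set of indecomposable cuts of weight $k$ is cofinite.

Next, let $\{p,q\}$ and $\{p,q'\}$ lie in indecomposable supports of size at most $k$. Count the indecomposable cuts of weight at most $k$ which have $p$ in their support and separate both endpoints of $q$ from both endpoints of $q'$. The number is $\G$--invariant. It is finite, because the indecomposable cuts of weight at most $k$ through $p$ form finitely many $p$--orbits. Modulo $\Gamma$, each $g(p,q,q')$ has the form $(p_1,q_1,b^mq_2)$, where $p_1=\langle b\rangle$ and $(p_1,q_1,q_2)$ ranges over a finite set. The count for this triple tends to infinity with $|m|$. Hence $\{p,q,q'\}$ is tame.
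\end{proof}

A \emph{Grushko tree} is a minimal $\Gamma$--tree with trivial edge groups and with trivial or $1$--ended vertex groups. Each edge $e$ defines a cut, whose support $\delta(e)$ consists of the lines through $e$. The \emph{Whitehead graph} $W_v$ has the edges at $v$ as vertices, and one edge for each line through $v$. The next lemma is a form of Whitehead's argument.

\begin{lemma}\label{Whitehead}
There is a Grushko tree in which no $\delta(e)$ properly contains the support of a non-zero cut.
\end{lemma}
\begin{proof}
List the weights of the edge orbits in decreasing order, and choose a tree for which the list is lexicographically least. Suppose a non-zero cut $\chi$ has support properly contained in $\delta(e)$. Then $\chi$ is non-constant on one side of $e$, and separates no line lying on that side. Going away from $e$ on that side, let $e_0$ be a last edge beyond which $\chi$ is non-constant. Let $v$ be its far endpoint. Beyond each other edge at $v$ the function $\chi$ is constant. Both values occur, and one occurs only finitely often. So $W_v\setminus\{e_0\}$ is disconnected and has a finite component $I$. This component is adjacent to $e_0$, as no non-zero cut has weight $0$.

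The $\Gamma_v$--translates of $I\cup\{e_0\}$ are disjoint. Indeed, let $1\ne h\in\Gamma_v$. If $he_0\in I$ and $e_0\in hI$, then $I\cup hI$ is a finite component of $W_v$, which gives a non-zero cut of weight $0$. Replacing $h$ by $h^{-1}$ if needed, we may assume $e_0\notin hI$. The connected set $h(I\cup\{e_0\})$ then avoids $e_0$. It is too large to lie in $I$, so it misses $I$.

We can therefore blow up $v$ equivariantly so that $e_0$ ends at a trivalent vertex with trivial stabilizer. Its other edges $f_1$ and $f_2$ lead to $I$ and to $v$, and $\delta(e_0)=\delta(f_1)\sqcup\delta(f_2)$. Collapsing the orbit of $e_0$ replaces one weight by two smaller ones, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cofinite}]
If $\Gamma$ is $1$--ended, apply Lemmas \ref{OneEnded} and \ref{ClassLemma}(1). Otherwise take the tree of Lemma \ref{Whitehead}. Write the cut of an edge $e$ as a sum of indecomposable cuts, and group the terms by class. By Lemma \ref{Cuts} the groups have disjoint supports, so only one has non-zero sum. Thus $\delta(e)$ lies in a class $z(e)$, and edges on a common line have the same class.

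If $\Gamma_v$ is trivial, then $W_v$ is connected. Blow up each other vertex $v$ to a star with one leaf for each component of $W_v$, and collapse the old edges. In the new tree $\Per$ is elliptic. Each vertex other than the centers of the stars carries a single class $z(e)$. Its stabilizer preserves that class, and is non-abelian since it contains two lines.

Consider a center $v$ which has non-abelian stabilizer or valence at least two. Each edge at $v$ separates two vertices with non-abelian stabilizers. By rigidity the edge has non-abelian stabilizer, which therefore lies in a member of the family $\mathcal H$ for $\Gamma_v$. An abelian splitting of $\Gamma_v$ relative to $\mathcal H$ would thus extend to one of $\Gamma$ relative to $\Per$. So Lemma \ref{OneEnded} gives a class $z$ with $\Gamma_v\le\Gamma_z$. By Lemma \ref{ClassLemma}(4), every neighbor of $v$ carries $z$. Hence all the classes $z(e)$ agree, and this class is $\Gamma$--invariant.
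\end{proof}

\section{Common Covers}\label{SecCovers}

The goal of this section is an equidistributed form of Theorem \ref{Leighton}. We identify a graph with its vertex set. To \emph{fix} a subset of a graph means to fix it pointwise.

\begin{definition}[Model]
Let $X$ be a connected locally finite graph. A group $Q\le\mathrm{Aut}(X)$ is \emph{locally determined} if, for some $k$, it contains every permutation which agrees on each $k$--ball with an element of $Q$. We then call $(X,Q)$ a \emph{model}. A \emph{lattice} is a subgroup acting freely with finitely many orbits.
\end{definition}

For trees these are the $k$--closed groups of \cite{BEW}. A locally determined group is closed, and its open subgroups are locally determined. We still have a model after adding to $X$ finitely many $Q$--orbits with compact open stabilizers.

\begin{theorem}\label{Equi}
Let $\Gamma$ and $\Gamma'$ be lattices in a model $(X,Q)$, where $\Gamma$ is a limit group and $\Gamma'$ is toral relatively hyperbolic. Give $Z=\Gamma\backslash Q$ its invariant probability measure. For each finite clopen partition of $Z$, there is a non-empty finite $\Gamma'$--set $\Omega$ and an equivariant map $\Omega\to Z$ such that the proportion of $\Omega$ over each part equals the measure of that part.
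\end{theorem}

If $\Gamma q$ has a finite $\Gamma'$--orbit, then $q\Gamma'q^{-1}$ is commensurable with $\Gamma$. So Theorem \ref{Leighton} follows from Theorems \ref{Equi} and \ref{Mes}.

Clopen subsets of $Z$ have rational measure, and the conclusion passes to finite disjoint unions with rational weights. It also passes from a finite index subgroup of $\Gamma'$ to $\Gamma'$, by refining the partition and inducing $\Omega$. We may therefore replace $Q$ by an open subgroup of finite index.

\begin{lemma}\label{Flat}
Let $E$ be a connected locally finite graph, and let $R\le\mathrm{Aut}(E)$ be a closed subgroup containing a lattice $\Z^d$.
\begin{enumerate}[label=(\arabic*)]
\item $R$ has a largest compact normal subgroup $K$. It is open, and every lattice embeds with finite index in $R/K$.
\item $R$ is locally determined.
\item Let $\alpha,\alpha':\Z^d\to R$ be isomorphisms onto lattices which agree modulo $K$. Every neighborhood of $1$ in $K$ contains an element $k$ such that, for some $N\geq1$, we have $k\alpha'(Na)k^{-1}=\alpha(Na)$ for all $a$.
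\end{enumerate}
Here and below all lattices are torsion-free.
\end{lemma}
\begin{proof}
Part (1) follows from Trofimov's theorem \cite{Trofimov}. The $K$--orbits $O$ are finite and are permuted freely by $\Z^d$. So $K\le\prod_O\mathrm{Sym}(O)$ is a \emph{group shift}, that is, a closed shift invariant subgroup of $F^{\Z^d}$ for a finite group $F$. Kitchens and Schmidt proved that group shifts are of finite type and have dense periodic points \cite{KS}.

Suppose a permutation agrees on each large ball with an element of $R$. Since $K$ is open, the elements for adjacent centers lie in the same coset of $K$. After translating, they all lie in $K$, and (2) follows from finite type.

For (3), let $\Z^d$ act on $E\sqcup E$ by $\alpha\sqcup\alpha'$. This action normalizes the group generated by $K\times K$ and the swap of the two copies. That group is again a group shift. A periodic point near the swap restricts on the second copy to the required $k$.
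\end{proof}

Suppose now that the limit group $\Gamma$ is non-abelian. We choose a tree $T$ on which $Q$ acts cocompactly, without inversions and with open stabilizers.
\begin{itemize}
\item If $\Gamma$ has infinitely many ends, accessibility gives a tree with compact edge stabilizers in which each $\Gamma_v$ has at most one end \cite{Dunwoody,KronMoller}. We regard all its vertices as non-flat.
\item If $\Gamma$ is $1$--ended and not a closed surface group, take the JSJ tree. Stabilizers are open by (F1) and (F3).
\item If $\Gamma$ is a closed surface group, then $Q$ acts on the circle $\partial X$ with compact kernel $K$. A profinite group acts on a circle through a finite quotient, so $K$ is open. Replace $Q$ by $K\Gamma_0$, where $\Gamma_0\le\Gamma$ is orientable of finite index. Take the tree dual to an essential simple closed curve, with flat vertices at the midpoints of its edges.
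\end{itemize}
In each case the non-flat vertex groups $\Gamma_v$ have smaller complexity.

We cut $X$ along $T$ as follows. For each orbit of edges $e$, add to $X$ an orbit of pairs $(x,e)$, called \emph{markers} of $e$. Choose an equivariant map $\tau:X\to T$ and a large radius $r$. For a vertex or edge $u$, let $X_u$ be the set of $x$ such that $u$ lies in the convex hull of $\tau(B_r(x))$. Then $\Gamma_u$ has finitely many orbits on $X_u$, and joining nearby points makes $X_u$ a connected graph. Every $k$--ball lies in some $X_v$. The set $X_e$ contains the markers of $e$, so an element fixing $X_e$ fixes $e$.

The \emph{branch} on one side of $e$ is the union of the $X_u$ on that side. The two branches meet in $X_e$. By local determination, two elements of $Q$ which agree on $X_e$ can be pasted together, one on each branch, to give an element of $Q$.

\begin{lemma}\label{VertexModel}
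For a non-flat vertex $v$, the image $Q^v$ of $Q_v$ in $\mathrm{Aut}(X_v)$ is locally determined.
\end{lemma}
\begin{proof}
Suppose a permutation $g$ of $X_v$ agrees with elements of $Q_v$ on all large balls. Using the markers, $g$ induces a permutation of the edges at $v$. On each $X_e$ it agrees with some $q_e\in Q_v$. This is clear when $X_e$ is finite, and follows from Lemma \ref{Flat}(2) otherwise. Extend $g$ by $q_e$ on the branch beyond $e$. The result agrees with $Q$ on every $k$--ball, so it lies in $Q$.
\end{proof}

The next lemma says that an automorphism can be changed along the far part of one flat without disturbing a transverse set.

\begin{lemma}\label{Independence}
Let the limit group $\Gamma$ be a lattice in a model $(X,Q)$. Let $E\subset X$ be a finite union of orbits of a maximal abelian subgroup $A$, with open stabilizer in $Q$. Let $S\subset X$ have bounded projection to $E$. Then there is a finite set $F$ such that each $g\in Q$ fixing $F$ agrees on $E$ with some $h\in Q$ fixing $S$.
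\end{lemma}
\begin{proof}
We induct on complexity. If $\Gamma$ is abelian, then $S$ is finite. Otherwise we use $T$. We always take $F$ so large that $g$ preserves $E$ and the finitely many vertices and edges under discussion.

We start with an observation. Let $v$ be non-flat, and let $E'\subset X_v$ be as in the statement for a maximal abelian subgroup $A'$ of $\Gamma_v$. Suppose $S'$ has bounded projection to $E'$, and lies in the union of $X_v$ and the branches beyond those edges at $v$ which $A'$ does not fix. Then the conclusion holds for $E'$ and $S'$. Indeed, let $S_v$ be the union of $S'\cap X_v$ and the sets $X_e$, over those of these edges whose branch meets $S'$. A geodesic from such a branch to $E'$ crosses $X_e$. By (F1), $S_v$ has bounded projection to $E'$, and by (F2) this remains true in the metric of $X_v$. Induction in $(X_v,Q^v)$ gives $h\in Q_v$ which fixes $S_v$ and agrees with $g$ on $E'$. Replace $h$ by the identity on the branches in question.

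If $A$ is elliptic but fixes no flat vertex, it fixes a non-flat vertex $v$ and no edge. Enlarge $r$ so that $E\subset X_v$, and apply the observation.

If $A=\Gamma_c$ for a flat vertex $c$, we may assume $E=X_c$. The branch beyond an edge $e$ at $c$ projects into $X_e$. So $S\cap X_c$ is finite, and $S$ meets only finitely many of these branches. On each of them, use the observation with $E'=X_e$ to replace $g$. Keep $g$ elsewhere.

Finally suppose that $A$ has an axis in $T$. By (F1), the branch beyond an edge of the axis projects into a half of the quasi-line $E$. Choose edges $e^\pm$ far out on the axis, so that the outer branches $X^\pm$ are disjoint and miss $S$. We may assume that $g$ fixes the finite set $E\setminus(X^+\cup X^-)$. There is an element $k$ which fixes $E$ and agrees with $g$ on $X_{e^+}$. If $X_{e^+}$ is finite, put it in $F$ and take $k=1$. Otherwise apply the previous case to the flat endpoint of $e^+$, with $E$ in the role of $S$. Let $h^+$ equal $k^{-1}g$ on $X^+$ and the identity elsewhere. Define $h^-$ in the same way, and put $h=h^+h^-$.
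\end{proof}

In the next lemma, if $\Gamma$ is abelian we take $T$ to be one flat vertex $c$ with $X_c=X$.

\begin{lemma}\label{Discrete}
There is a locally determined subgroup $Q_*\le Q$ which has the same orbits on $X$ as $Q$, contains $\Gamma$ and a $Q$--conjugate of $\Gamma'$, and induces a discrete group on $X_c$ for each flat vertex $c$.
\end{lemma}
\begin{proof}
Let $R_c$ be the image of $Q_c$ in $\mathrm{Aut}(X_c)$, and let $K_c$ be as in Lemma \ref{Flat}. Choose, $Q$--equivariantly, finite index subgroups $\Lambda_c\le R_c/K_c$ contained in the images of $\Gamma_c$ and $\Gamma'_c$. Let $\alpha_c:\Lambda_c\to\Gamma_c$ and $\alpha'_c:\Lambda_c\to\Gamma'_c$ be the lifts. Say that $q\in Q$ is \emph{$N$--periodic at $c$} if
\[q\,\alpha'_c(Na)=\alpha_{qc}(Nq_*a)\,q\quad\text{on }X_c\text{, for all }a\in\Lambda_c.\]
We claim that for any $q_0\in Q$ and $o\in X$, there is an $N$ and an element $q$ with $qo=q_0o$ which is $N$--periodic at every $c$.

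List the flat vertices $c_1,c_2,\dots$ in order of the distance from $o$ to $X_{c_n}$, and let $x_n\in X_{c_n}$ be nearest to $o$. By (F1) and (F2), the set $S_n=\{o\}\cup\bigcup_{i<n}X_{c_i}$ projects into a ball of uniform radius about $x_n$. There are finitely many orbits of pairs $(c,x)$ with $x\in X_c$. So Lemma \ref{Independence} applies to $X_{c_n}$ and $S_n$ with $F=B_s(x_n)$, for a radius $s$ independent of $n$.

The map $Q_c\to R_c$ is open. By Lemma \ref{Flat}(3), any element of $Q$ therefore agrees on $B_s(x)$ with one which is $N$--periodic at $c$ for some $N$. Modulo $\Gamma'$ in the source and $\Gamma$ in the target, there are finitely many choices of $c$, $x$ and the restriction to $B_s(x)$. So one $N$ works for all of them.

Given $q_{n-1}$, choose $g$ which agrees with it on $B_s(x_n)$ and is $N$--periodic at $c_n$. Take $h$ fixing $S_n$ and agreeing with $q_{n-1}^{-1}g$ on $X_{c_n}$. Then $q_n=q_{n-1}h$ is $N$--periodic at $c_1,\dots,c_n$. A limit point of the $q_n$ proves the claim.

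Let $Q_*$ be the group of elements which are everywhere $N$--periodic when $\Gamma$ is used in place of $\Gamma'$. It contains $\Gamma$, and it contains $q\Gamma'q^{-1}$ for $q$ as in the claim. Finitely many applications of the claim with $\Gamma'=\Gamma$ show that it has the same orbits as $Q$ when $N$ is sufficiently divisible. Since $K_c$ is open, $q_*$ is determined by a large ball, so periodicity is a local condition. Finally, an element of $Q_*$ fixing a large ball centered in $X_c$ commutes on $X_c$ with the lattice $\alpha_c(N\Lambda_c)$. It therefore fixes $X_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Equi}]
We induct on complexity. After adding an orbit to $X$, we may assume that the partition is given by the map $z\mapsto zx\in\Gamma\backslash Qx$ for some $x\in X$. This map takes the measure of $Z$ to the uniform measure. We can therefore replace $Q$ by the group $Q_*$ of Lemma \ref{Discrete}, and $\Gamma'$ by its conjugate. If $\Gamma$ is abelian, $Z$ is now finite and we take $\Omega=Z$.

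Otherwise, let $Z_u$ be the quotient of $Z$ by the group fixing $X_u$. For an edge or a flat vertex this is a finite set with the uniform measure. For non-flat $v$ it is a finite union of quotients of $Q^v$ by limit groups of smaller complexity. By induction and Lemma \ref{VertexModel}, there are finite $\Gamma'_v$--sets $\Omega_v\to Z_v$ which are uniformly distributed over $Z_e$ for each edge $e$ at $v$, and over $\Gamma\backslash Qx$ for each $x\in X_v$. In particular $\Gamma'_v$ is virtually a limit group.

If there are flat vertices, take $N$ sufficiently divisible and put $\Omega_c=Z_c\times\Gamma'_c/N\Gamma'_c$. Theorem \ref{Omni} gives finite index normal subgroups $\Delta_v\le\Gamma'_v$ with $\Delta_v\cap\Gamma'_e=N\Gamma'_c\cap\Gamma'_e$ for each edge $e=(v,c)$. Replace $\Omega_v$ by $\Omega_v\times\Gamma'_v/\Delta_v$. At both ends of $e$, every point now has stabilizer $N\Gamma'_c\cap\Gamma'_e$ in $\Gamma'_e$. If there are no flat vertices, the groups $\Gamma'_e$ are trivial and this step is unnecessary.

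Take disjoint copies so that all the $\Omega_u$ have the same size. The sets at the two ends of $e$ have the same point stabilizers, and their fibers over $Z_e$ have the same size. They are therefore isomorphic as $\Gamma'_e$--sets over $Z_e$. Choosing these isomorphisms equivariantly identifies all the $\Omega_u$ with a single finite $\Gamma'$--set $\Omega$.

A point of $\Omega$ gives compatible points of all the $Z_u$. Working outwards in $T$, lift them to elements $q_u\in Q$ which agree on the sets $X_e$. These induce a covering map of $T$, which is an automorphism. So they paste to a permutation of $X$, and this lies in $Q$ by local determination. It is unique modulo $\Gamma$ because $\Gamma$ acts freely. This defines the required map $\Omega\to Z$.
\end{proof}

\section{Towers and Surfaces}\label{SecTowers}

In this section we prove Theorem \ref{Surfaces}. The main point is that, in finite covers, loops in a limit group can be made to bound surfaces of small genus.

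\begin{definition}[Realization]
A \emph{realization of degree $d$} of a group $H$ is a finite list of subgroups whose indices sum to $d$, together with embeddings of them in one limit group $L$. The \emph{elevations} of $w\in H$ are the components of the preimage of a loop representing $w$ in the corresponding covers. The realization has \emph{genus at most $g$ on $w$} if the images in $L$ of all the elevations together bound a compact oriented surface of total genus at most $g$.
\end{definition}

\begin{proposition}\label{SmallGenus}
Let $H$ be a limit group, $w_1,\dots,w_k\in H$ and $\varepsilon>0$. Then $H$ has a realization, of some degree $d$, with genus at most $\varepsilon d$ on each $w_i$.
\end{proposition}

We regard a tower over $B$ as a complex. It is built from a complex for $B$ by successively attaching tori $S^1\times T^{r}$ along $S^1\times\{0\}$ to closed edge paths. We use the product cell structure, where $T^r$ has one vertex. The new edges are then loops, which we call \emph{$t$--edges}. The \emph{height} of a torus is $1$ if its attaching path has no $t$--edge. Otherwise it is one more than the largest height of a torus whose $t$--edges this path uses. The height of the tower is the largest height of a torus.

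Any subcomplex formed by the base and some of the tori is a tower, and the whole complex is a tower over it. Collapsing the remaining $t$--edges gives a retraction to the subcomplex. A finite cover of the subcomplex pulls back under this retraction to a tower over that cover.

\begin{lemma}\label{FewLetters}
\begin{enumerate}[label=(\arabic*)]
\item Proposition \ref{SmallGenus} holds for free groups.
\item Suppose it holds for a limit group $B$. Let $M$ be a tower over $B$, and let $w_i\in M$ be loops with $n_i$ $t$--edges. For each $\varepsilon>0$, $M$ has a realization, of some degree $d$, with genus at most $(n_i+\varepsilon)d$ on each $w_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Marshall Hall's theorem, there is a finite cover of a rose in which all non-trivial elevations are embedded cycles. Its fundamental group embeds in the free group on its edges. Compose this embedding with every signed permutation of the edges. Each elevation is a word in distinct letters, so some signed permutation of order two inverts it. Its images therefore occur in inverse pairs, and these bound annuli.

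(2) Let $\rho:M\to B$ be the retraction. Take a realization $\phi_a:B_a\to L$ of degree $d_0$, with genus at most $\varepsilon d_0$ on each $\rho(w_i)$. Each $\rho^{-1}(B_a)$ is a tower over $B_a$. We extend $\phi_a$ over it one generator $t$ at a time. If $t$ centralizes the maximal abelian subgroup $C$, extend the centralizer of $\phi_a(C)$ in $L$ by a new generator $s$. By normal forms, both $t\mapsto s$ and $t\mapsto s^{-1}$ define embeddings, and we keep both. After repeating entries, we have the same number $m$ of extensions of each $\phi_a$, all into one limit group. The images of each $t$ occur in inverse pairs.

An elevation of $w_i$ cobounds a planar surface with its $t$--edges and the corresponding elevation of $\rho(w_i)$. Attach these planar surfaces to $m$ copies of the surface for $\rho(w_i)$. Then glue the $mn_id_0$ boundary circles coming from $t$--edges in inverse pairs. Each gluing adds at most one to the genus.
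\end{proof}

The next lemma shows that in a finite cover one level of a tower can be absorbed into the base, apart from a sparse set of tori.

\begin{lemma}\label{Sparse}
Let $M$ be a tower of height $n\ge1$ over a free group, let $w_1,\dots,w_k\in M$, and let $\varepsilon>0$. There is a finite index subgroup $M'\le M$ with the following properties. It is a tower over a group $B$, which is a tower of height at most $n-1$ over a free group. The elevations of the $w_i$ use at most $\varepsilon[M:M']$ $t$--edges outside $B$, counted with multiplicity.
\end{lemma}
\begin{proof}
Take the base to be a rose with group $F$. Let $c_1,\dots,c_s$ be the cyclically reduced attaching words of the tori of height one. Call the other tori, and their attaching loops, \emph{higher}.

We first arrange that the retraction to $F$ takes no higher loop into a conjugate of any $\langle c_j\rangle$. Changing the product structure of the last torus, attached along $c$, lets its collapse send its generators to $c^{l},c^{l^2},\dots$ for any $l$. Consider a loop not conjugate into the centralizer of any $c_j$. If it is conjugate into the previous stage, or into the last torus, then its image has the same property for large $l$. Otherwise its image is a cyclic word $g_1c^{l_1}\cdots g_pc^{l_p}$ with fixed $g_i\notin\langle c\rangle$ and large $|l_i|$. This is loxodromic for a peripheral structure containing the centralizers of $c$ and of the $c_j$. Now proceed down the tower. Heights are unchanged.

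We will pass to covers twice and \emph{mark} some $t$--edges of height one. After marking, we \emph{saturate}: we repeatedly mark all $t$--edges of any torus whose attaching path uses a marked edge. In any cover, each edge is used a bounded number of times by attaching paths and by elevations of the $w_i$. So if the higher tori lift with degree at most $m$, saturation multiplies the number of marked edges by at most a constant. This constant depends only on $m$ and on the complex being covered.

\emph{First cover.} Let $u_1,\dots,u_p$ be the cyclically reduced roots of the images in $F$ of the higher loops, up to conjugacy and inversion. There is an $m$ such that $\langle F\mid c_j^N,u_i^m\rangle$ is a $C'(1/6)$ presentation for all $N\ge m$. Its pieces have length at most some $\ell\ge1$ independent of $N$. This group is residually finite \cite{WiseSC,Agol}. Take a finite quotient which is injective on a large ball, and pull back the corresponding cover $Y$ of the rose. The higher tori lift with degree at most $m$. The elevations of the $c_j$ are embedded cycles of length at least $N$, and two of them share at most $\ell$ edges. Each edge lies on at most $C=\sum|c_j|$ of them.

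Declare each of these cycles \emph{special} independently with probability $\delta$. Call an edge of a cycle \emph{private} if all other cycles through it are special. Each cycle has at least $N/(C\ell)$ edges, no two of which lie on a common other cycle. So it has no private edge with probability at most $(1-\delta^C)^{N/(C\ell)}$, which is less than $\delta$ for large $N$. Declare the cycles without a private edge special as well. For some outcome, the special cycles make up at most a proportion $2\delta$ of the total length.

Mark the $t$--edges of their tori, and saturate. Since $m$ does not depend on $\delta$, we can make the number of marked edges in the elevations of the $w_i$ at most $\varepsilon/2$ times the degree. This bound persists in further covers.

\emph{Second cover.} Because of their private edges, the remaining cycles form part of a basis of $\pi_1Y$, up to conjugacy. So the union $Y_1$ of $Y$ and their tori is homotopy equivalent to a wedge of circles and tori. Replace it by this wedge. The images of the higher loops under the retraction to $Y_1$ are not conjugate into its tori, as one sees by retracting further to $F$.

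By Theorem \ref{Omni}, for all sufficiently divisible $N'$ there is a finite cover of $Y_1$ in which each torus is unwrapped exactly $N'$ times in every direction. Moreover, in its pullback the higher tori lift with degree bounded independently of $N'$. In each torus $S^1\times(\mathbb R/N'\Z)^r$ of the cover of $Y_1$, mark the $t$--edges along which a coordinate passes from $N'-1$ to $0$. Saturate. For large $N'$, the newly marked edges contribute at most $\varepsilon/2$ times the degree.

In each of these tori, contract $S^1\times[0,N'-1]^r$ to $S^1$. This is a homotopy equivalence, since the tori meet the rest of the cover of $Y_1$ only in vertices. It turns that cover into a tower of height one over a graph, all of whose $t$--edges are marked. Let $B$ be given by this graph together with the unmarked higher tori. By saturation this is a subcomplex. Its height is at most $n-1$, and all $t$--edges outside it are marked.
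\end{proof}

\begin{proof}[Proof of Proposition \ref{SmallGenus}]
The statement passes to finitely generated subgroups by restricting covers. So we may assume that $H$ is a tower over a free group, and induct on its height. Height zero is Lemma \ref{FewLetters}(1). Otherwise take $M'$ and $B$ from Lemma \ref{Sparse}, and apply Lemma \ref{FewLetters}(2) to the list of all elevations in $M'$. Each $w_i$ has at most $[H:M']$ elevations. The result is therefore a realization of $H$, of some degree $d$, with genus at most $2\varepsilon d$ on each $w_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Surfaces}]
We may assume that there is at least one edge. Orient the surfaces, let $b$ be the total number of boundary components, and take $\varepsilon$ small compared with $1/b$. In each limit vertex group, pass to a finite index subgroup in which all elevations of the boundary elements have degree at least $1/\varepsilon$. Then apply Proposition \ref{SmallGenus} to these elevations. By repeating entries and taking free products, we obtain realizations of all the limit vertex groups with a common even degree $d$ and a common target $L$. Each boundary element has an even number, at most $\varepsilon d$, of elevations, and they bound a surface of genus at most $\varepsilon d$.

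Let $\Sigma$ be a compact connected orientable surface of positive genus. A degree $d$ cover of $\partial\Sigma$ extends to a connected cover of $\Sigma$ whenever its number of components has the parity of $d\chi(\Sigma)$ \cite[Lemma 3.2]{Neumann}. So our covers extend to a finite cover of a graph of spaces for $G$, with one surface $\widehat\Sigma$ over each $\Sigma$. Since $\chi(\Sigma)\le-1$, the genus of $\widehat\Sigma$ is at least $(d-b\varepsilon d)/2\ge b\varepsilon d+2$.

The map from $\partial\widehat\Sigma$ to $L$ therefore extends over $\widehat\Sigma$ with two handles to spare. Send these handles onto a new free factor $F_2$. On a component of the cover we obtain a homomorphism to $L*F_2$ satisfying Theorem \ref{Strict}.
\end{proof}

\section{Quasi-Isometric Rigidity}\label{SecMain}

Let $G$ be a $1$--ended non-abelian limit group, and let $G'$ be a toral relatively hyperbolic group quasi-isometric to $G$. We identify their JSJ trees with one tree $T$, and regard both groups as subgroups of the quasi-isometry group $\G$ of $G$. A \emph{core} is a component of the forest obtained from $T$ by deleting the surface vertices and their edges.

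\begin{proposition}\label{Core}
The stabilizer in $G'$ of a core is virtually a limit group.
\end{proposition}
\begin{proof}
A core with no rigid vertex has abelian stabilizer, so assume that there is one. We will embed a finite index subgroup of the stabilizer in a group obtained from $G$ by extending centralizers.

For each rigid vertex $v$, Theorem \ref{Cofinite} gives a connected locally finite graph $X_v$ on a $\G_v$--orbit of pairs of neighbors of $v$. We choose these graphs $\G$--equivariantly. Both $G_v$ and $G'_v$ act on $X_v$ as lattices. By (F1) and (F3), a given quasi-isometry is uniformly close to the isomorphisms it induces between these graphs.

\emph{Step 1. Linear parts.} Let $e=(v,c)$ be an edge with $v$ rigid. By Theorem \ref{Cofinite}, $G_e$ acts as a lattice on any $\G_e$--orbit in $X_v$. Apply Lemma \ref{Flat}(1) to the closure of $\G_e$ acting on this orbit. The lattices $G_e$, $G'_e$ and $g^{-1}G_{ge}g$ are commensurable modulo a compact open normal subgroup $K$, whose orbits are uniformly bounded. So each $g\in\G$ is at bounded distance from an affine map on the coset of $G_e$ corresponding to $e$. Modulo $G$, only finitely many cosets of $K$ occur. Hence only finitely many linear parts occur, and for a given $g$ the bound is uniform in $e$.

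Let $V_c\subset\Q\otimes G_c$ be spanned by the groups $G_e$ of the edges from $c$ to rigid vertices. Let $f:G_c\to G_{gc}$ be the quasi-isometry induced by $g$. Parallel cosets have the same linear part. So for $a\in G_e$ there is a vector $\lambda(a)$ such that
\[f(x+na)-f(x)=n\lambda(a)+O(1)\quad\text{uniformly in }x\in G_c\text{ and }n\in\Z.\]
The elements $a$ with this property form a subgroup, on which $\lambda$ is additive. Thus $g$ induces a linear isomorphism $V_c\to V_{gc}$, and $\G_c$ acts on $V_c$ through a finite group. The same argument identifies $V_c$ with the corresponding subspace of $\Q\otimes G'_c$. Both $G_c$ and $G'_c$ act trivially on it.

Choose a $\G$--invariant family of bases of the spaces $V_c$, with a finite non-zero number at each $c$. A \emph{framed vertex} $\hat c$ is a flat vertex together with one of these bases. Two framed vertices in one $\G$--orbit determine a linear isomorphism.

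\emph{Step 2. Densities.} For each $\G$--orbit of adjacent pairs $(v,\hat c)$ with $v$ rigid, choose an orbit $\mathcal F$ of \emph{flags} $(x,\hat c)$ with $x\in X_v$. By Theorem \ref{Cofinite}, $G\backslash\mathcal F$ is finite. Push its uniform measure forward to $G\backslash\G\hat c$. We claim that the resulting measure $\mu$ depends only on $\G\hat c$, and not on $\mathcal F$. This plays the role of the cylinder numbers of \cite{SW}.

Let $n_{\mathcal F}(\hat c)$ be the number of $G_c$--orbits of flags of $\mathcal F$ at $\hat c$. An element $g$ gives a bijection from these flags to those at $g\hat c$, at finite distance from $f:G_c\to G_{gc}$. For large balls $D$ in the abelian group $G_{gc}$, counting flags gives
\[n_{\mathcal F}(\hat c)\,|f^{-1}(D)|=n_{\mathcal F}(g\hat c)\,|D|+o(|D|).\]
So $n_{\mathcal F}(g\hat c)/n_{\mathcal F}(\hat c)$ is independent of $\mathcal F$, which proves the claim.

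\emph{Step 3. A finite cover.} Add the flags to the graphs $X_v$. Let $Q_v$ consist of the permutations of $X_v$ which agree on every $k$--ball with an element of $\G_v$. Then $(X_v,Q_v)$ is a model. Take $k$ large. For $q\in Q_v$, the elements of $\G_v$ that agree with $q$ along the flags at $\hat c$ then all send $\hat c$ to one framed vertex $q\hat c$, and all lie in one coset of $K$. So $q$ has the linear part determined by $\hat c$ and $q\hat c$.

Consider the maps $gq:X_v\to X_{gv}$, with $g\in\G$ and $q\in Q_v$, modulo $G$. They form a finite union of quotients of $Q_v$ by limit groups. Theorem \ref{Equi} gives a finite $G'_v$--set $\Omega_v$ over this space such that, for each flag $y$ at $v$, the images $\omega y$ are uniformly distributed in $G\backslash\G y$. If $\omega$ lies over $gq$, then conjugation by $gq$ embeds its stabilizer in $G_{gv}$.

Fix frames $\hat c$ in a $G'$--equivariant way. Call $\omega\hat c\in G\backslash\G\hat c$ the \emph{color} of $\omega$ at $c$. It is invariant under $G'_e$, where $e=(v,c)$. By Step 2, its distribution is $\mu$ for every rigid neighbor $v$ of $c$. Let $\Omega_c$ be a disjoint union of copies of $G'_c/NG'_c$, colored in the proportions $\mu$. Take $N$ so divisible that the following hold:
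\begin{itemize}
\item $B_e=NG'_c\cap(\Q\otimes G'_e)$ lies in $G'_e$, acts trivially on $\Omega_v$, and is deep enough for Theorem \ref{Omni};
\item the linear map determined by any color $G\hat c_1$ takes $NG'_c\cap V_c$ into $G_{c_1}$.
\end{itemize}
As in the proof of Theorem \ref{Equi}, use Theorem \ref{Omni} to make all $G'_e$--stabilizers in $\Omega_v$ equal to $B_e$. Then equalize sizes and glue along the edges, preserving colors. A point stabilizer is a finite index subgroup $G''$ of the stabilizer of the core.

\emph{Step 4. The embedding.} For large $m$, let $G^+$ be obtained from $G$ by replacing each flat vertex group $A$ by $A\times\Z^m$. This is a limit group. We define a morphism from the graph of groups of $G''$ to that of $G^+$. On rigid vertex groups use the embeddings of Step 3. A flat vertex group has the form $NG'_c$ and has a color $G\hat c_1$. Map its direct summand $NG'_c\cap V_c$ to $G_{c_1}$ linearly, and map a basis of a complement to distinct generators of $\Z^m$. The maps at the two ends of an edge agree on $B_e$, because both are the linear map determined by the color. Finally, twist each edge at its flat end by a further generator of $\Z^m$, using a different generator for each edge.

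The morphism is injective on vertex groups. At a rigid vertex the induced map of Bass--Serre trees is locally injective, since $gq$ is injective on neighbors. At a flat vertex, edges in different orbits are separated by the twists. Edges in one orbit are separated because $B_e$ is the full preimage of the target edge group. The map of trees is therefore injective, and $G''$ embeds in $G^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $G'$ be quasi-isometric to a limit group $G$. By Theorem \ref{Mes}, we may assume that $G'$ is toral relatively hyperbolic and LERF. If $G$ is abelian or a closed surface group, then $G'$ is virtually abelian or virtually a closed orientable surface group, and we are done.

Suppose $G$ is any other $1$--ended limit group. The stabilizers in $G'$ of cores and of surface vertices are finitely generated and fall into finitely many conjugacy classes. By Proposition \ref{Core} and LERF, we may pass to a finite index subgroup in which all core stabilizers are limit groups, and all surfaces are orientable of positive genus. Collapsing the cores gives a splitting to which Theorem \ref{Surfaces} applies.

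Finally suppose that $G$ has infinitely many ends. By \cite{PW}, $G'$ is a free product of a free group and of $1$--ended groups quasi-isometric to factors of $G$. Each of these factors has a finite index normal subgroup which is a limit group. Consider the kernel of the map from $G'$ to the product of the resulting finite quotients. By Kurosh's theorem it is a free product of finitely many limit groups.
\end{proof}

\section{A Cyclic Hierarchy Is Not Enough}\label{SecExample}

\begin{proof}[Proof of Theorem \ref{Example}]
Let $S$ be a closed orientable hyperbolic surface. Let $u$ be a simple closed geodesic, and let $v$ be a primitive closed geodesic whose complementary regions are discs. The number of times a closed geodesic crosses $v$ is at least a positive multiple of its length. The number of times it crosses $u$ is at most a multiple of its length. So there is a constant $C$ such that
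\[i(\lambda,\tilde u)\le C\,i(\lambda,\tilde v)\]
for every weighted multicurve $\lambda$ in every finite cover of $S$. Here $\tilde u$ and $\tilde v$ denote the full preimages. Fix $n>C$ and let
\[G=\langle\pi_1S,t\mid tut^{-1}=v^n\rangle.\]
This group is torsion-free, and it is hyperbolic by \cite{BFComb}. Its defining splitting shows that $G\in\mathcal{ATEH}$. By Theorem \ref{Main}, it suffices to show that no finite index subgroup $G_0$ is a limit group.

Suppose that $G_0$ is one. It splits as a graph of closed surface groups $\pi_1S_a$. Among the homomorphisms from $G_0$ to towers over free groups which are injective on every $\pi_1S_a$, choose one whose tower is shortest. The tower is not free. Some $\pi_1S_a$ is not elliptic in the tree of its last step, since otherwise we could compose with the retraction to the previous stage.

The edge groups of this tree are cyclic. So translation length on each $\pi_1S_a$ is intersection number with a weighted multicurve $\lambda_a$ (see \cite[Section 5.1]{GL}), and not all the $\lambda_a$ are empty. Sum the translation lengths of generators of the edge groups of $G_0$. Computing at the two ends of the edges gives
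\[\sum_a i(\lambda_a,\tilde u)=n\sum_a i(\lambda_a,\tilde v)>0.\]
This contradicts $n>C$.
\end{proof}

\end{document}
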